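\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\tr}{\mathsf{tr}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\Mod}{\mathsf{MCG}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\Ad}{\mathsf{Ad}}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Ff}{{\mathcal F}}
\newcommand{\Jj}{{\mathcal J}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\X}{{\mathfrak X}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\f}{\mathsf{t}}
\newcommand{\bS}{\overline{\Sigma}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Action of normal subgroups]
{Action of normal subgroups of the mapping class group on representation varieties}
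\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be a compact oriented surface of genus $g$ with $n$ boundary
components, $3g-3+n>0$, and let $G$ be a compact connected semisimple Lie group.
For almost every choice of boundary conjugacy classes, every infinite normal
subgroup of the mapping class group is ergodic, and indeed weakly mixing, on each
component of the relative $G$-character variety. If $g\ge2$ or $G=\SU(2)$, this
holds whenever no boundary class is central in a simple factor. In particular, all
terms of the Johnson filtration of a closed surface act ergodically. In genus zero
and higher rank, further exceptional boundary classes do occur.
\end{abstract}
\maketitle

\section{Introduction}

Fix a compact connected oriented surface $\Sigma$ of genus $g$, with boundary
components $B_1,\dots,B_n$ and fundamental group $\pi$, and assume $3g-3+n>0$.
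Write $\Mod=\Mod(\Sigma)\subset\Out(\pi)$ for the group of orientation-preserving
mapping classes that preserve each $B_i$. Twists about the boundary are trivial
in this group.

Let $G$ be a compact connected semisimple Lie group and let
$\Cc=(C_1,\dots,C_n)$ be conjugacy classes in $G$. Put
\begin{align*}
\Hom_\Cc(\pi,G)&=\{\rho\in\Hom(\pi,G):\rho(B_i)\in C_i\text{ for all }i\},\\
\X_\Cc(G)&=\Hom_\Cc(\pi,G)/G .
\end{align*}
The group $\Mod$ preserves each connected component of $\X_\Cc(G)$, as well as the
finite symplectic measure $\mu$ \cite{GHJW,Hu}. We call a subgroup \emph{ergodic}
if it acts ergodically on each component, and \emph{weakly mixing} if it acts
ergodically on the square of each component. Let $\Jj\subset\Mod$ be the normal
subgroup generated by the Dehn twists $\tau_a$ about null homologous simple
closed curves $a$.

The full group $\Mod$ is ergodic when $G=\SU(2)$, by Goldman \cite{Go2} (see also
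\cite{GX1}). Pickrell and Xia proved this for every $G$ when $g\ge2$, and for almost
every $\Cc$ on the 1-holed torus \cite{PX1,PX2}. Goldman and Xia \cite{GX2} showed
that $\Jj$ is ergodic when $(g,n)=(1,2)$, $G=\SU(2)$ and $\Cc$ is generic.
For closed surfaces, Funar and March\'e \cite{FuM} proved that $\Jj$ is ergodic
when $G=\SU(2)$, and Bouilly \cite{Bo} proved that the Torelli group is ergodic for
every $G$. Bouilly asked about the deeper terms of the Johnson filtration
\cite[Question 1]{Bo}. Again for closed surfaces and $G=\SU(2)$, March\'e and Wolff
\cite{MW} showed that almost every orbit of a noncentral normal subgroup is dense,
a property weaker than ergodicity. Subgroups that are not normal can fail to be
ergodic even when they are generated by twists about filling multicurves \cite{Sa}.

Let $\g_1,\dots,\g_m$ be the simple ideals of the Lie algebra of $G$. Let
$\Sigma_j$ be obtained from $\Sigma$ by gluing a disc to each $B_i$ for which
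$\Ad(C_i)$ is the identity on $\g_j$. Call $\Cc$ \emph{nondegenerate} if
$\Sigma_j=\Sigma$ for all $j$. For $G=\SU(2)$ this means that the boundary traces
$c=(c_1,\dots,c_n)$ lie in $(-2,2)^n$.

\begin{thm}\label{thm:main}
Every infinite normal subgroup of $\Mod$ is weakly mixing, hence ergodic, on
$\X_\Cc(G)$ in each of the following cases:
\begin{enumerate}
\item $g\ge2$ and $\Cc$ is nondegenerate (for instance, $\Sigma$ is closed);
\item $G=\SU(2)$ and $\Cc$ is nondegenerate;
\item $\Cc$ lies outside a null set which depends only on $\Sigma$ and $G$.
\end{enumerate}
\end{thm}

In genus at least two we have a criterion valid for all $G$ and all $\Cc$.

\begin{thm}\label{thm:iff}
Suppose $g\ge2$. A normal subgroup of $\Mod$ is ergodic on $\X_\Cc(G)$ if and only
if its image in every $\Mod(\Sigma_j)$ is infinite. It is then weakly mixing.
\end{thm}

\begin{cor}\label{cor:J}
If $g\ge2$, then $\Jj$ and all terms of its derived series are weakly mixing for all
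$G$ and $\Cc$. So are all terms of the Johnson filtration if $\Sigma$ is closed.

If $(g,n)=(1,2)$ and $G=\SU(2)$, then $\Jj$ is ergodic exactly when
$c\in(-2,2)^2$ or $c=\pm(2,-2)$. In the last case the moduli space is a point.
\end{cor}

To our knowledge, Theorem~\ref{thm:main}(3) is new even for the full group $\Mod$
when $g=0$ and $G$ has higher rank. There, ``almost every'' cannot be replaced by
``nondegenerate'': see Section~\ref{sec:example}. We do not decide whether it can be
so replaced when $g=1$ and $G$ has a simple factor of rank at least two.

The proof starts from an observation of \cite{MW}, which extends Bouilly's use of
bounding pairs. If $N$ is normal, $\phi\in N$ and $b=\phi(a)$, then
$\tau_b^k\tau_a^{-k}\in N$. Those papers use the independence of the rotation
angles of $\tau_a$ and $\tau_b$ to approximate a single twist. We use it to compare
frequencies. For an $N$-invariant function $f$, the sequences $f(\tau_a^kx)$ and
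$f(\tau_b^kx)$ are equal. The frequencies of the first are eigenvalues of
$\rho(a)$ in representations of $G$, and those of the second are eigenvalues of
$\rho(b)$. If $1$ is the only common frequency, then $f$ is $\tau_a$-invariant.
Most of the work consists in separating these eigenvalues while $\Cc$ is held fixed.
For case (3) we must also prove that $\Mod$ itself is ergodic. The walls that
required machine computation in \cite{GX2} are excluded here by unique
factorization in the ring of functions on $\Hom(\pi,G_\C)$.

\section{Class functions and twist flows}

This section reduces the ergodicity of a normal subgroup to that of $\Mod$,
together with the nonvanishing of certain polynomials.

\subsection{Simple factors}\label{sec:factors}
We may assume $n\ge1$: if $\Sigma$ is closed, remove a disc, give the new boundary
the trivial class, and replace the normal subgroup by its preimage. Then $\pi$ is
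free, so representations lift to the universal cover $G_1\times\dots\times G_m$
of $G$. Each component of $\X_\Cc(G)$ is therefore the quotient by a finite group of
a product $\X_1\times\dots\times\X_m$, where $\X_j$ is a relative character variety
of the simple group $G_j$. The quotient map is $\Mod$-equivariant and preserves the
measure class. We call the $\X_j$ \emph{factors}.

Until Section~\ref{sec:proofs}, $G$ is simple and simply connected, with Lie algebra
$\g$, maximal torus $T$ and Weyl group $W$. We write $R=\Hom_\Cc(\pi,G)$ and
$\X=R/G$, and assume these are nonempty. Let $\bS$ be $\Sigma$ with a disc glued to
each $B_i$ whose class is central. The geometric intersection number $i(a,b)$ is
always computed in $\bS$. \emph{Standard generators} of $\pi$ are the usual ones,
with relation
\begin{equation}\label{eq:rel}
[E_1,F_1]\cdots[E_g,F_g]\,B_1\cdots B_n=1 .
\end{equation}

We use the following standard facts \cite{AMM,GHJW,SL}. The space $R$ is connected.
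Its principal orbit type stratum $R^U$ is an open, dense, connected real analytic
manifold, and $\mu$ is the volume of the symplectic manifold $\X^U=R^U/G$. The
representations with finite centralizer are smooth points of $R$. If there are
any, they include $R^U$, and $\dim\X=(2g-2)\dim G+\sum\dim C_i$. In particular,
\emph{a polynomial function that is nonzero at one point of $R$ is nonzero almost
everywhere.}

\subsection{Twisting}
Let $a$ be an oriented simple closed curve. Then $\rho(a)$ is conjugate to
$\exp\theta$ for a unique $\theta$ in the closed fundamental alcove. Put
$\lambda_a(\rho)=\exp\theta\in T$. If $\rho(a)=h\lambda_a(\rho)h^{-1}$ is regular and
$t\in T$, cut the flat bundle along $a$ and reglue it by $hth^{-1}$.

\begin{prop}[\cite{Go1,Go2}]\label{prop:twist}
This defines a $\mu$-preserving action of $T$ on the open subset of $\X$ where
$\rho(a)$ is regular. It preserves $\lambda_a$ and, with the appropriate sign
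convention, $\tau_ax=\lambda_a(x)\cdot x$. For a smooth real class function $\kappa$,
the Hamiltonian flow of $\kappa(\rho(a))$ moves $x$ by a one-parameter subgroup of
$T$ depending only on $\lambda_a(x)$.
\end{prop}

Let $\sS$ be the set of isotopy classes of oriented simple closed curves that are
nonseparating if $g\ge1$, and essential and nonperipheral if $g=0$. The twists
$\tau_a$, $a\in\sS$, generate $\Mod$ \cite[Chapter 4]{FaM}. For $a,a'\in\sS$ and a
character $\omega$ of $T$, put
\begin{equation}\label{eq:P}
P_\omega=\prod_{w,w'\in W}\big((w\omega)(\lambda_a)-(w'\omega)(\lambda_{a'})\big).
\end{equation}
By its $W\times W$ symmetry, $P_\omega$ is a polynomial in the characters of
$\rho(a)$ and $\rho(a')$. We say that $\X$ \emph{separates curves} if $P_\omega$ is not
identically zero on $R$ whenever $i(a,a')>0$ and $\omega$ is a nontrivial character
of $T$ that is trivial on the center $Z(G)$.

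\begin{lem}\label{lem:recur}
Suppose $\X$ separates curves. Let $a,b\in\sS$ with $i(a,b)>0$, let $\chi$ be a
nontrivial character of $T$, and let $\eta$ be a $\tau_b$-invariant measurable
function on $\X$. Then $\chi(\lambda_a)\ne\eta$ almost everywhere. In particular,
$\rho(a)$ is almost everywhere regular.
\end{lem}
\begin{proof}
Suppose $\chi(\lambda_a)=\eta$ on a set of positive measure. By Poincar\'e recurrence
there is $k\ge1$ such that $\chi(\lambda_a)\circ\tau_b^k=\chi(\lambda_a)$ on a set of
positive measure. Now $\lambda_a\circ\tau_b^k=\lambda_{a'}$ for $a'=\tau_b^{-k}(a)$,
and $i(a,a')=k\,i(a,b)^2>0$ \cite[Proposition 3.2]{FaM}. For $\omega=\chi^{|Z(G)|}$
the polynomial $P_\omega$ vanishes on a set of positive measure, a contradiction.
For the last assertion, let $\chi$ be a root and $\eta=1$.
\end{proof}

\begin{prop}\label{prop:key}
Let $\X_1=\X,\X_2,\dots,\X_m$ be factors over $\Sigma$, each of which separates
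curves. Let $N$ be a normal subgroup of $\Mod$ with infinite image in $\Mod(\bS)$,
and let $f\in L^2(\X_1\times\dots\times\X_m)$ be $N$-invariant. Then for each
$a\in\sS$, the function $f$ is invariant under the twisting action of $T$ along $a$
in the first variable alone. If moreover $\Mod$ is ergodic on $\X$, then $f$ is
independent of the first variable.
\end{prop}
\begin{proof}
An infinite normal subgroup of $\Mod(\bS)$ contains a pseudo-Anosov element
\cite[Chapter 7]{Iv}. Taking a power, we find $\phi\in N$ such that $b=\phi(a)$
satisfies $i(a,b)>0$. Since
$\tau_b^k\tau_a^{-k}=\phi\,(\tau_a^k\phi^{-1}\tau_a^{-k})\in N$,
\begin{equation}\label{eq:same}
f\circ\tau_a^k=f\circ\tau_b^k\qquad\text{for all }k .
\end{equation}

Let $\mathbf T=T\times T_2\times\dots\times T_m$ be the product of the maximal tori,
and regard $\lambda_a,\lambda_b$ as $\mathbf T$-valued. By Lemma~\ref{lem:recur},
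twisting along $a$ and twisting along $b$ are two actions of $\mathbf T$ defined
almost everywhere. They give two orthogonal decompositions
$f=\sum_\psi f^a_\psi=\sum_\psi f^b_\psi$, indexed by the characters of $\mathbf T$,
with
\[
f^a_\psi\circ\tau_a^k=\psi(\lambda_a)^kf^a_\psi,\qquad
f^b_\psi\circ\tau_b^k=\psi(\lambda_b)^kf^b_\psi .
\]
Fix a character $\chi$ of $\mathbf T$ that is nontrivial on $T$. For $e\in\{a,b\}$
consider the operators
\[
u\longmapsto\frac1K\sum_{k=0}^{K-1}\chi(\lambda_a)^{-k}\,(u\circ\tau_e^k).
\]
They have norm at most $1$ on $L^2$. They multiply $f^e_\psi$ by
$\frac1K\sum_k(\psi(\lambda_e)/\chi(\lambda_a))^k$, which converges boundedly to the
indicator function of $\{\psi(\lambda_e)=\chi(\lambda_a)\}$. Letting $K\to\infty$ and
using \eqref{eq:same}, we get
\begin{equation}\label{eq:freq}
\sum_\psi\mathbf 1_{\{\psi(\lambda_a)=\chi(\lambda_a)\}}f^a_\psi
=\sum_\psi\mathbf 1_{\{\psi(\lambda_b)=\chi(\lambda_a)\}}f^b_\psi .
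\end{equation}
Each set on the right is null: fix all variables but the first, note that
$\lambda_b$ is $\tau_b$-invariant, and apply Lemma~\ref{lem:recur}. The terms on the
left are mutually orthogonal, because twisting along $a$ preserves $\lambda_a$.
So each of them vanishes, and the term $\psi=\chi$ gives $f^a_\chi=0$.
This proves that $f$ is $T$-invariant.

By Proposition~\ref{prop:twist}, $f$ is then invariant under each $\tau_a$,
$a\in\sS$, acting on the first variable alone. These twists generate $\Mod$, so the
last assertion follows from Fubini's theorem.
\end{proof}

The vanishing of $P_\omega$ only says that some $(w\omega)(\lambda_a)$ occurs among the
$(w'\omega)(\lambda_{a'})$. The next lemma replaces ``some'' by ``every''. Let $M$ be an
analytic manifold of representations on which $\rho\mapsto\rho(a)$ is a submersion
to $G$. Then
\[
\widetilde M=\{(\rho,hT,t)\in M\times G/T\times T:\rho(a)=hth^{-1}\}
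\]
is an analytic manifold. The group $W$ acts on it by
$(\rho,hT,t)\mapsto(\rho,hw^{-1}T,wtw^{-1})$.

\begin{lem}\label{lem:mono}
Suppose $P_\omega=0$ on $M$, and let $\widetilde M_0$ be a $W$-invariant connected
component of $\widetilde M$. Then on the image of $\widetilde M_0$ in $M$,
\begin{equation}\label{eq:all}
\{(w\omega)(\lambda_a):w\in W\}\subset\{(w'\omega)(\lambda_{a'}):w'\in W\}.
\end{equation}
\end{lem}
\begin{proof}
The functions $\prod_{w'}\big((w\omega)(t)-(w'\omega)(\lambda_{a'}(\rho))\big)$, for
$w\in W$, are analytic on $\widetilde M_0$ and their product is zero. So one of them
vanishes identically. Since $W$ permutes them transitively, they all do.
\end{proof}

\section{Ergodicity}

We shall use Got\^o's theorem in the following form: \emph{every element of $G$ is a
commutator $[A,A']$ with $A$ regular.} Indeed, let $A$ lift a Coxeter element of $W$.
A Coxeter element fixes no nonzero vector in the Lie algebra of $T$, so
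$t\mapsto[A,t]$ maps $T$ onto $T$. It also has exactly $\dim T$ orbits of roots, so
$A$ is regular.

\subsection{The group $\SU(2)$}
Let $G=\SU(2)$ and $c\in(-2,2)^n$, and write $\f_a=\tr\,\rho(a)$. If $g\ge1$, then
$R$ contains an irreducible representation: choose the $\rho(B_i)$ with noncentral
product and solve \eqref{eq:rel}. If $g=0$ and $R$ contains no irreducible
representation, then $\X$ is finite, hence a point.

\begin{lem}\label{lem:indep}
Suppose $R$ contains an irreducible representation. Let $a,a'$ be essential
nonperipheral simple closed curves that are not isotopic as unoriented curves.
Then the functions $1,\f_a^l,\f_{a'}^l$, $l\ge1$, are linearly independent on $R$.
\end{lem}
\begin{proof}
By Charles and March\'e \cite{CM}, the products of traces along multicurves without
contractible components form a basis of the coordinate ring of the
$\mathsf{SL}(2,\C)$-character variety. This ring is thus free over the polynomials in
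the boundary traces. So the multicurves without peripheral components give a basis
of the coordinate ring of the fiber over $c$. By Whang \cite[Theorem 1.1]{Wh}, that
fiber is normal and irreducible. Near an irreducible unitary character it is smooth
of complex dimension $6g-6+2n$, and $\X$ is a totally real submanifold of that real
dimension. Hence $\X$ is Zariski dense in the fiber.
\end{proof}

Let $p_l$ be the polynomial with $p_l(u+u^{-1})=u^l+u^{-l}$. It has degree $|l|$.

\begin{prop}\label{prop:su2}
Either $\X$ is a point or $\X$ separates curves.
\end{prop}
\begin{proof}
If $\omega(\mathrm{diag}(u,u^{-1}))=u^l$ with $l\ne0$, then
$P_\omega=(p_l(\f_a)-p_l(\f_{a'}))^2$. Apply Lemma~\ref{lem:indep}.
\end{proof}

\subsection{Surfaces of genus at least two}
Let $g\ge2$, with $G$ and $\Cc$ arbitrary. By Got\^o's theorem, $\rho(E_1)$ and
$\rho(F_1)$ may be prescribed freely. So almost every $\rho$ has finite centralizer
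and is regular on every curve of $\sS$. We first show that twisting along a curve
changes a trace along any curve crossing it. For $\SU(2)$, the top Fourier
coefficient used for this purpose was computed in \cite{CM}.

Let $\beta$ be the highest short root, all roots counting as short in the simply
laced case. Let $V$ be the irreducible unitary representation of highest weight
$\beta$. Each short root $\gamma$ is a weight of $V$ of multiplicity one. Let
$v_\gamma$ be a unit vector of that weight. For a regular element $A\in hTh^{-1}$
and $D\in G$, set
\[
Q^\pm(A,D)=\prod_{\gamma\text{ short}}|\la Dhv_{\pm\gamma},hv_\gamma\ra|^2 .
\]
This is a polynomial function of $D$ and of the coset of $h$ modulo the normalizer
of $T$. That coset is a regular algebraic function of the regular element $A$. So
$Q^\pm$ becomes a polynomial on $G\times G$ after multiplication by a power of the
discriminant of $A$.

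\begin{lem}\label{lem:coeff}
If $A$ is regular and $D$ is not central, then $Q^\pm(A,D')\ne0$ for some conjugate
$D'$ of $D$.
\end{lem}
\begin{proof}
Take $A\in T$. Each factor is analytic on the connected conjugacy class of $D$, so
we may treat one $\gamma$ at a time. For the sign $+$, take $D'\in T$.

The short roots generate the root lattice and form one $W$-orbit. So for the sign
$-$ we may assume $D\in T$ and $\gamma(D)\ne1$. Write $D=zd$, where $z\in\ker\gamma$
and $d$ is a noncentral diagonal element of the root subgroup $\SU(2)_\gamma$.
Under this subgroup, $v_\gamma$ generates a copy of $\mathrm{Sym}^2\C^2$ with lowest
weight vector $v_{-\gamma}$. The element $z$ commutes with $\SU(2)_\gamma$ and acts
trivially on this copy. Conjugate $d$ in $\SU(2)_\gamma$ to a nondiagonal matrix $d'$.
Then $|\la zd'v_{-\gamma},v_\gamma\ra|$ is the squared modulus of an off-diagonal
entry of $d'$, which is not zero.
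\end{proof}

Fix $\xi$ in the open positive chamber with $w_0\xi=-\xi$, where $w_0$ is the longest
element of $W$.

\begin{lem}\label{lem:cross}
Let $a,b\in\sS$ be in minimal position in $\bS$, with $k=i(a,b)>0$. Let $\rho_s$ be
the twist of $\rho$ along $a$ by $\exp(s\xi)$. For almost every $\rho\in R$, the
function $s\mapsto\tr_V\,\rho_s(b)$ is a nonconstant trigonometric polynomial.
\end{lem}
\begin{proof}
For $A=h\exp(\theta)h^{-1}$ with $\theta$ in the open alcove, put $\xi(A)=\Ad(h)\xi$.
Let $\Pi(A)$ be the orthogonal projection of $V$ onto $\ell(A)=\C hv_\beta$, the
eigenline of $\xi(A)$ of largest frequency. Then $\xi(A^{-1})=-\xi(A)$ and
$\ell(A^{-1})=\C hv_{-\beta}$.

Base $\pi$ at a point of $b$. Let $\alpha_j$ be the loop that follows $b$ to its
$j$-th crossing with $a$, goes around $a^{\pm1}$ according to the sign of the
crossing, and returns. Put $\alpha_{k+1}=b\alpha_1b^{-1}$ and $A_j=\rho(\alpha_j)$.
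By the definition of twisting,
\[
\tr_V\,\rho_s(b)=\tr_V\big(e^{s\xi(A_1)}\cdots e^{s\xi(A_k)}\rho(b)\big).
\]
The coefficient of the largest possible frequency, which is positive, equals
$\tr_V(\Pi(A_1)\cdots\Pi(A_k)\rho(b))$. It is nonzero provided that $\ell(A_j)$ is not
orthogonal to $\ell(A_{j+1})$ for $1\le j\le k$.

Fix $j$ and write $\alpha=\alpha_j$. Let $\Sigma'$ be $\Sigma$ cut along $a$. The part
of $b$ from the $j$-th crossing to the next is an embedded arc $e$ in $\Sigma'$.
Closing $e$ up along $a$, in either direction, gives a loop $\delta$ with
$\alpha_{j+1}=\delta\alpha^{\pm1}\delta^{-1}$. The sign is $+$ exactly when $e$ joins
the two copies of $a$. It suffices to show that
$Q^\pm(\rho(\alpha),\rho(\delta))\ne0$ almost everywhere, and for this it suffices to
find one $\rho\in R$ at which it is defined and nonzero. By Lemma~\ref{lem:coeff}, we
need only the following, for one of the choices of $\delta$.

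\smallskip
\emph{There are a regular $A$ and a noncentral $D$ such that, for every conjugate $D'$
of $D$, some $\rho\in R$ has $\rho(\alpha)=A$ and $\rho(\delta)=D'$.}
\smallskip

\emph{Case 1: $e$ joins the two copies of $a$.} Then $\alpha$ and $\delta$ freely
generate the fundamental group of a 1-holed torus in $\Sigma$. Its complement has
positive genus, so any values on $\alpha,\delta$ extend to a point of $R$.

\emph{Case 2: $e$ returns to the same copy and does not separate $\Sigma'$.}
A neighborhood of $a\cup e$ is then a pair of pants with connected complement. By
the classification of surfaces there are standard generators with
$E_1=\alpha^{\pm1}$ and $E_2=\delta^{\pm1}$. Put $\rho(F_i)=1$ for $i\ge2$ and solve
\eqref{eq:rel} with $\rho(E_1)$ regular. The value $\rho(E_2)$ remains arbitrary.

\emph{Case 3: $e$ separates $\Sigma'$.} Call the pieces $S_1,S_2$, with $S_2$ of
positive genus. The two choices of $\delta$ are the boundary loops $\delta_1,\delta_2$
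of these pieces that contain $e$. We have $\pi_1(\Sigma')=\pi_1(S_1)*\pi_1(S_2)$, and
$\delta_1,\delta_2$ differ by a factor $\alpha^{\pm1}$. Fix a regular $A$. This
prescribes a noncentral conjugacy class on the other copy of $a$.

Since $a$ and $b$ form no bigon in $\bS$, the piece $S_1$ has a handle, or a boundary
component other than $\delta_1$ with noncentral prescribed class. So the value on
$\delta_1$ is not constant on the connected space of representations of
$\pi_1(S_1)$ with the prescribed classes. It therefore takes a noncentral value $D$,
and also every conjugate $D'$. The conditions $\rho(\delta_1)=D'$ and $\rho(\alpha)=A$
determine $\rho(\delta_2)$, and this value is realized using a handle of $S_2$.
The resulting representation of $\pi_1(\Sigma')$ has conjugate values on the two
copies of $a$, so it extends to $\pi$.
\end{proof}

\begin{prop}\label{prop:high}
If $g\ge2$, then $\X$ separates curves.
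\end{prop}
\begin{proof}
Suppose $P_\omega=0$ on $R$, for some $a,a',\omega$ as in the definition. Since
$\omega$ is trivial on $Z(G)$, the function $P_\omega$ depends only on $\Ad\circ\rho$,
which factors through $\pi_1(\bS)$. So we may assume that $a,a'$ are in minimal
position in $\bS$.

We claim that \eqref{eq:all} holds on a nonempty open set $U\subset R$. In rank one
this is immediate, because $W\omega=\{\omega,\omega^{-1}\}$. Suppose the rank is at
least two. Let $M\subset R$ be the open set of representations with finite
centralizer at which $\rho\mapsto\rho(a)$ is a submersion. Choose standard generators
with $E_1=a$. Fix values of all generators other than $E_1$ so that $\rho(F_1)=1$,
$\rho(E_2)$ is regular, and \eqref{eq:rel} holds. Each $A\in G$ then gives a point
$\rho^A\in R$ with $\rho^A(E_1)=A$.

Let $\ft'$ be the Cartan subalgebra fixed by $\rho(E_2)$, and let $O$ be the set of
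$A\in G$ fixing no nonzero vector of $\ft'$. At $\rho^A$, differentiate the left side
of \eqref{eq:rel} in the variables $F_1,E_2,F_2$. The image of this derivative is
the orthogonal complement of the vectors fixed by $A$, $\rho(E_2)$ and $\rho(F_2)$.
For $A\in O$ it is all of $\g$, so $\rho^A\in M$ by the implicit function theorem.

The complement of $O$ is a finite union of subgroups $L$, the centralizers of nonzero
vectors of $\ft'$. For each of them, the set $\{(hT,t):hth^{-1}\in L\}$ has codimension
at least two in $G/T\times T$:
\begin{itemize}
\item For regular $t$, the condition forces $hTh^{-1}\subset L$. This has codimension
$\dim G-\dim L\ge2$ in $G/T$.
\item The singular noncentral $t$ have codimension at least one in $T$. The class of
such a $t$ generates $G$, so the condition on $hT$ also has positive codimension.
\item The central $t$ have codimension $\dim T\ge2$.
\end{itemize}
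So the $W$-invariant set $\{(hT,t):hth^{-1}\in O\}$ is connected. The section
$A\mapsto\rho^A$ embeds it equivariantly in a component $\widetilde M_0$ of
$\widetilde M$, which is therefore $W$-invariant. The map $\widetilde M_0\to M$ is a
local diffeomorphism where $t$ is regular. Lemma~\ref{lem:mono} now proves the claim.

Let $\rho\in U$ with $\rho(a')$ regular, and twist $\rho$ along $a'$ by $\exp(s\xi)$.
This preserves $\lambda_{a'}$. By \eqref{eq:all}, each $(w\omega)(\lambda_a)$ stays in a
finite set for small $s$. The characters $w\omega$ have finite common kernel, since
$W$ acts irreducibly on the Lie algebra of $T$. By continuity, $\lambda_a$ is constant
for small $s$. As $U$ has positive measure, this contradicts Lemma~\ref{lem:cross}.
\end{proof}

\subsection{Holed spheres and holed tori}
Let $g\le1$. We now let $\Cc$ vary and work on $\Hom(\pi,G)=G^k$, where $k=2g+n-1$.
The spaces $R$ are the fibers of a semialgebraic map from $G^k$ to a space of
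dimension $n\dim T$. For almost every $\Cc$ the classes $C_i$ are regular, so that
$\bS=\Sigma$, and by Sard's theorem $R$ is empty or a manifold of dimension
$k\dim G-n\dim T$. A semialgebraic subset of $G^k$ of codimension at least $d$ meets
almost every $R$ in codimension at least $d$. In particular, for almost every $\Cc$
the points of $R^U$ have finite centralizer.

\begin{prop}\label{prop:gensep}
For almost every $\Cc$, the space $\X$ separates curves.
\end{prop}
\begin{proof}
There are countably many triples $(a,a',\omega)$, so it suffices to show that no
$P_\omega$ vanishes on all of $M=G^k$. Suppose one does. Every $a\in\sS$ belongs to a
free basis of $\pi$, so $\widetilde M\cong G/T\times T\times G^{k-1}$ is connected. By
Lemma~\ref{lem:mono}, \eqref{eq:all} holds on $G^k$.

Choose a root subgroup $\SU(2)\subset G$ on whose diagonal torus $\omega$ has degree
$l\ne0$. Restricting \eqref{eq:all} to $\Hom(\pi,\SU(2))$ gives
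$\prod_{l'}\big(p_l(\f_a)-p_{l'}(\f_{a'})\big)=0$, where $l'$ runs over a finite set of
integers. One of these factors then vanishes identically on $\SU(2)^k$. This
contradicts Lemma~\ref{lem:indep}.
\end{proof}

It remains to prove that $\Mod$ is ergodic. Let $\Ff$ be the set of functions
$\kappa(\rho(a))$ on $G^k$, where $\kappa$ is the real or imaginary part of a character
of $G$, and $a$ is a boundary curve or belongs to $\sS$.

\begin{lem}\label{lem:span}
Suppose $n\ge2$. At some point of $G^k$, the differentials of the functions in $\Ff$
span a space of dimension $(k-1)\dim G$.
\end{lem}
\begin{proof}
Here $k\ge3$. Write $\pi=\pi'*\la B_n\ra$, where $\pi'$ is free on the standard
generators other than $B_1$ and $B_n$. Identify $\pi'$ with the quotient of $\pi$ by
the normal closure of $B_n$. Let $\delta=E_1$ if $g=1$, and $\delta=B_{n-1}$ if $g=0$.
Then $B_n\delta$ represents a curve of $\sS$. For $\nu\in\pi'$, pushing the last
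boundary component around $\nu$ gives a mapping class, represented by an automorphism
$\phi_\nu$ of $\pi$. It induces the identity on the quotient $\pi'$, and it conjugates
$B_n$ by a lift of $\nu$.

For $\sigma\in\Hom(\pi',G)$, $Y\in\g$ and $\epsilon\in\R$, let $\rho$ extend $\sigma$ with
$\rho(B_n)=\exp(\epsilon Y)$. The function
\[
\Psi_{\nu,\epsilon}(\sigma,Y)=\epsilon^{-1}
\big(\kappa(\rho(\phi_\nu(B_n\delta)))-\kappa(\rho(\phi_\nu(\delta)))\big)
\]
extends analytically to $\epsilon=0$, where its value is
\[
\Psi_{\nu,0}(\sigma,Y)=\la\Ad(\sigma(\nu))Y,H\ra .
\]
Here $H\in\g$ is the gradient of $\kappa$ at $\sigma(\delta)$. Choose $\sigma$ with dense
image, and $\kappa$ and $Y$, so that $H\ne0$ and $Y\ne0$. We claim that the common
kernel of the $d\Psi_{\nu,0}$ at $(\sigma,Y)$ is the tangent space to the $G$-orbit.

Extend $\Ad\circ\sigma$ to an algebra homomorphism $r:\R[\pi']\to\End(\g)$. It is onto
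by Burnside's theorem, because $\g\otimes\C$ is simple. Let a dot denote the
derivative along a vector of the common kernel. Then for all $q\in\R[\pi']$,
\begin{equation}\label{eq:kernel}
\la\dot r(q)Y,H\ra+\la r(q)\dot Y,H\ra+\la r(q)Y,\dot H\ra=0 .
\end{equation}
Suppose $r(q)=0$. Applying \eqref{eq:kernel} to $q'qq''$ gives
$\la r(q')\dot r(q)r(q'')Y,H\ra=0$ for all $q',q''$, so $\dot r(q)=0$. Thus $\dot r$
descends to a derivation of $\End(\g)$, which must be inner. This says that the
cocycle $\dot\sigma$, with values in $\g\cong\mathsf{ad}\,\g\subset\End(\g)$, is a
coboundary in $\End(\g)$. Since $\mathsf{ad}\,\g$ is a direct summand of the $G$-module
$\End(\g)$, it is a coboundary in $\g$. After subtracting a vector tangent to the
orbit, we have $\dot\sigma=0$, hence $\dot H=0$. Now \eqref{eq:kernel} gives $\dot Y=0$,
which proves the claim.

So $(k-1)\dim G$ of the $d\Psi_{\nu,0}$ are linearly independent at $(\sigma,Y)$, and
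this persists for small $\epsilon\ne0$. For such $\epsilon$ the map
$(\sigma,Y)\mapsto\rho$ is a local diffeomorphism, and $\Psi_{\nu,\epsilon}$ is a linear
combination of functions in $\Ff$. The span cannot be larger, since it annihilates
the tangent space to the orbit.
\end{proof}

\begin{prop}\label{prop:generg}
For almost every $\Cc$, the group $\Mod$ is ergodic on $\X$.
\end{prop}
\begin{proof}
For the 1-holed torus this is \cite[Theorem 2.1.4]{PX1}, so let $n\ge2$. The functions
in $\Ff$ extend to regular functions on the complexification $G_\C^k$. Let $\Delta$ be
the subvariety where their differentials span a space of dimension less than
$(k-1)\dim G$. It is proper by Lemma~\ref{lem:span}. Write
$\Delta=\Delta_1\cup\Delta_2$, where $\Delta_1$ is the union of the components of
codimension one and $\Delta_2$ is the union of the others.

Since $G_\C^k$ is semisimple and simply connected, its coordinate ring is factorial
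\cite{Po} and its units are constant. So $\Delta_1$ has a reduced equation $p$, unique
up to a scalar, with $p=1$ if $\Delta_1$ is empty. Conjugation by $G$ preserves
$\Delta$, and so do the automorphisms of $\pi$ that represent mapping classes. Each of
these maps therefore multiplies $p$ by a scalar. The scalar has modulus one, because
the map preserves $G^k$ and $0<\max_{G^k}|p|<\infty$. Thus $|p|^2$ is a
$\Mod$-invariant polynomial function on $G^k/G$.

For almost every $\Cc$, the following all hold: $\X$ separates curves, the points of
$R^U$ have finite centralizer, $R^U\not\subset\Delta$, and $R^U\cap\Delta_2$ has
codimension at least two in $R^U$. Fix such a $\Cc$, and let $\Omega\subset\X^U$ be the
image of $R^U\setminus\Delta$. The functions of $\Ff$ coming from the boundary are
constant on $\X$. So the Hamiltonian vector fields of those coming from $\sS$ span the
tangent space at each point of $\Omega$.

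Let $f$ be a bounded measurable $\Mod$-invariant function on $\X$. By
Propositions~\ref{prop:twist} and~\ref{prop:key}, with $N=\Mod$, it is invariant under
the flows of these vector fields. Its distributional derivatives on $\Omega$ therefore
vanish, so $f$ is almost everywhere constant on each component of $\Omega$.

Apply this first to $|p|^2$. This function is analytic on the connected manifold
$\X^U$, so it is constant there. The constant is not zero, as
$R^U\not\subset\Delta$. Hence $\Delta_1$ misses $R^U$. It follows that
$R^U\setminus\Delta=R^U\setminus\Delta_2$ is connected. So $\Omega$ is connected and has
full measure, and every $f$ as above is almost everywhere constant.
\end{proof}

\subsection{Proofs of the main results}\label{sec:proofs}
Let $G$ be semisimple again and let $N$ be normal in $\Mod$. Cover a component of
$\X_\Cc(G)$ by $\X_1\times\dots\times\X_m$ as in Section~\ref{sec:factors}. Suppose
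that for each $j$:
\begin{enumerate}
\item[(a)] $\X_j$ separates curves;
\item[(b)] $\Mod$ is ergodic on $\X_j$;
\item[(c)] $N$ has infinite image in $\Mod(\Sigma_j)$.
\end{enumerate}
Apply Proposition~\ref{prop:key} to each variable of
$(\X_1\times\dots\times\X_m)^2$ in turn. It shows that every $N$-invariant function
in $L^2$ is constant. So $N$ is weakly mixing on the given component.

\begin{proof}[Proof of Theorem~\ref{thm:iff}]
Condition (a) is Proposition~\ref{prop:high}. Condition (b) holds for $g\ge2$ and all
boundary classes by \cite[Theorem 1.1]{PX2}. So (c) implies weak mixing.

Conversely, suppose $N$ has finite image in $\Mod(\Sigma_j)$. The action of $\rho$ on
$\g_j$ factors through $\pi_1(\Sigma_j)$. So the function
$\tr(\Ad\,\rho(E_1)|_{\g_j})$ has a finite $N$-orbit. It takes infinitely many values on
each component, since $\rho(E_1)$ is arbitrary. Some elementary symmetric function of
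its orbit is therefore a nonconstant continuous $N$-invariant function there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Almost every $\Cc$ is nondegenerate, so we may assume (c) in all three cases.
Theorem~\ref{thm:iff} covers case (1), and also case (3) when $g\ge2$. In case (2),
there is nothing to prove if the moduli space is a point. Otherwise (a) is
Proposition~\ref{prop:su2} and (b) is Goldman's theorem \cite{Go2}; closed surfaces
fall under case (1). In case (3) with $g\le1$, use Propositions~\ref{prop:gensep}
and~\ref{prop:generg} for each simple factor and each of the finitely many lifts
of $\Cc$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:J}]
Let $g\ge2$. The image of $\Jj$ in each $\Mod(\Sigma_j)$ contains twists about two
intersecting curves, and so contains a nonabelian free group. Hence all terms of its
derived series are infinite, and Theorem~\ref{thm:iff} applies. For closed $\Sigma$,
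each term of the Johnson filtration contains a term of the derived series of $\Jj$.

Let $(g,n)=(1,2)$ and $G=\SU(2)$. The group $\Jj$ is infinite, so it is ergodic when
$c\in(-2,2)^2$. Suppose instead that, say, $c_2=\pm2$. An essential null homologous
simple closed curve bounds a pair of pants with $B_1$ and $B_2$. In suitable standard
generators, its twist fixes $E_1,F_1$ and conjugates $B_1,B_2$ by $(B_1B_2)^{\pm1}$.
Since $\rho(B_2)$ is central, $\Jj$ acts trivially. The moduli space is that of the
1-holed torus with boundary trace $c_1c_2/2$. It is a point if this trace is $-2$,
and has dimension two otherwise.
\end{proof}

\subsection{An exceptional 4-holed sphere}\label{sec:example}

\begin{prop}
For $(g,n)=(0,4)$ and $G=\SU(4)$, there is a nondegenerate $\Cc$ such that
$\X_\Cc(G)$ has dimension two and $\Mod$ acts trivially on it.
\end{prop}
\begin{proof}
Let $\epsilon=1/10$. Choose an irreducible triple of regular elements
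$D_1,D_2,D_3\in\SU(3)$ with product $1$, whose eigenvalues have arguments in
$(-\epsilon,\epsilon)$. Let $C_j$ be the class of
$e^{3i\epsilon}\oplus e^{-i\epsilon}D_j$ for $j\le3$, and let $C_4$ be the class of
$e^{-9i\epsilon}\oplus e^{3i\epsilon}I_3$. For $j\le3$, an element of $C_j$ moves each unit
vector of $\C^4$ through a spherical distance of at most $3\epsilon$. Equality holds
only for its eigenvectors of eigenvalue $e^{3i\epsilon}$.

Let $\rho\in\Hom_\Cc(\pi,G)$, and let $v$ be a unit vector with
$\rho(B_4)v=e^{-9i\epsilon}v$. Then $\rho(B_1B_2B_3)$ moves $v$ through the distance
$9\epsilon$. The triangle inequality forces $\rho(B_j)v=e^{3i\epsilon}v$ for $j\le3$. So
$\rho$ preserves $\C v\oplus v^\perp$, and $\rho(B_4)$ commutes with the image of $\rho$.
Restriction to $v^\perp$ identifies $\X_\Cc(G)$ with the $\SU(3)$ moduli space of the
3-holed sphere for the classes of the $D_j$. Its dimension is $3\cdot6-2\cdot8=2$.

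Each curve of $\sS$ bounds a pair of pants with $B_4$ and some other $B_j$. In suitable
generators, its twist conjugates these two loops by their product and fixes the other
two. The images of the two loops commute, so the twist acts trivially.
\end{proof}

\end{document}
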